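\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=490pt,textheight=650pt,centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Gs}{\mathsf{G}}
\newcommand{\mass}{\mathsf{m}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\St}{St}

\title{The anomalous dimension of a $3$-dimensional\\ ferromagnet in the $\epsilon$-expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
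We study the Ising and $\varphi^4$ models on $\Z^3$, with nearest-neighbour couplings inside horizontal planes and spread-out vertical couplings that decay as $|t|^{-2-\epsilon}$. The effective dimension is $4-2\epsilon+O(\epsilon^2)$. For small $\epsilon>0$, we prove pointwise upper and lower power-law bounds on the critical two-point function, with anomalous dimension
\[
\eta=\Big(\frac{12-\pi^2}{27}+o(1)\Big)\epsilon^2
\]
and anisotropy exponent $z=(2-\eta)/(1+\epsilon)$. This is the two-loop prediction of the Wilson--Fisher expansion, in a setting where the wave function renormalisation diverges. We also prove that critical block spins are not Gaussian. The proof uses an exact flow equation for the Ursell functions, and closes it with the Lee--Yang theorem.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

At the upper critical dimension $d=4$, the critical behaviour of weakly coupled $|\varphi|^4$ models is known in detail \cite{GK85,BBS14,ST16}. Slade and Tomberg \cite{ST16} proved, for any number of components, that the critical two-point function is asymptotic to a multiple of $|x|^{-2}$. In other words, the anomalous dimension $\eta$ vanishes and the wave function renormalisation is finite.

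Below four dimensions, Wilson and Fisher \cite{WF72,Wils72} predicted that a non-Gaussian fixed point takes over, and that in dimension $4-\varepsilon$ the exponent $\eta$ is a positive multiple of $\varepsilon^2$ to leading order. Rigorous work on this expansion has obtained a continuous dimension from hierarchical interactions \cite{BS75,ACG13}, or from isotropic long-range interactions \cite{BMS03,Slad18}. These models have non-Gaussian fixed points and non-classical exponents. However, their kinetic term is not renormalised, and the two-point function keeps its Gaussian exponent \cite{LSW17}. They therefore do not test the prediction for $\eta$.

Anomalous field dimensions have been computed for planar models by exact solution, and for fermions in $1+1$ dimensions by convergent expansions \cite{BGPS94}. For the nearest-neighbour Ising model on $\Z^3$, several very recent preprints address non-Gaussianity and strict improvements of the infrared bound; see \cite{Scal26} and its references. As far as we know, they do not determine the value of $\eta$.

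In this paper, we prove the $\varepsilon^2$ law for $\eta$, including its coefficient, for a translation-invariant ferromagnet on $\Z^3$. The interaction is short-range in two directions and long-range in the third. The long-range direction supplies the continuous parameter, and the short-range directions carry a local gradient term which is renormalised by a power of the scale. In physics, such models describe a planar quantum Ising system coupled to a heat bath, with the third coordinate as imaginary time \cite{PFGKS04}; see also \cite{DTR16}. We know of no earlier proof of this law for a lattice ferromagnet.

\subsection{The model}

We write points of $\Z^3$ as $X=(x,t)$, with $x=(x^{(1)},x^{(2)})\in\Z^2$ and $t\in\Z$. The single-spin measure $\rho$ is either the Ising measure $\delta_1+\delta_{-1}$, or $e^{-g_0\varphi^4-\nu_0\varphi^2}d\varphi$ with any $g_0>0$ and $\nu_0\in\R$. We fix $K>0$ such that the nearest-neighbour model on $\Z^2$ with coupling $K$ has an exponentially decaying two-point function. For $\epsilon\ge0$ and $R\ge1$, let
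\begin{equation}
J(t)=R^{-1}\min\{1,(R/|t|)^{2+\epsilon}\}.
\end{equation}
Given $\beta>0$ and a finite $\Lambda\subset\Z^3$, the model is the probability measure proportional to
\begin{equation}
\exp\Big(\frac K2\sum_{|x-y|=1}\sum_t\varphi_{x,t}\varphi_{y,t}
+\frac\beta2\sum_x\sum_{t,t'}J(t-t')\varphi_{x,t}\varphi_{x,t'}\Big)\prod_{X\in\Lambda}\rho(d\varphi_X),
\end{equation}
where all sites lie in $\Lambda$. Moments increase with $\Lambda$, and $\langle\cdot\rangle$ denotes their limit as $\Lambda\uparrow\Z^3$. The \emph{two-point function} is $G(X)=\langle\varphi_0\varphi_X\rangle$.

The critical Gaussian model with these couplings has covariance of order $(|k|^2+|\omega|^{1+\epsilon})^{-1}$ in Fourier space. Thus $t$ scales as $|x|^{2/(1+\epsilon)}$, and the effective dimension is $2+2/(1+\epsilon)$.

\subsection{Main results}

For $\eta\in[0,1]$, let
\begin{equation}
z(\eta)=\frac{2-\eta}{1+\epsilon},\qquad
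\Gcal_\eta(x,t)=\min\big\{(1+|x|)^{-z(\eta)-\eta},\,(1+|t|)^{-1-\eta/z(\eta)}\big\}.
\end{equation}
Gaussian decay corresponds to $\Gcal_0$. We write $f\sim g$ when $f/g\to1$, and $f\asymp g$ when $f/g$ is bounded away from $0$ and $\infty$.

\begin{theorem}\label{thm:eta}
Fix $\rho$ and $K$. There are $\epsilon_0,R_0>0$, and functions $\eta_\pm$ on $[0,\epsilon_0]$ with $\eta_\pm(0)=0$ and
\begin{equation}\label{e:eta}
\eta_\pm(\epsilon)\sim\frac{12-\pi^2}{27}\,\epsilon^2\qquad\text{as }\epsilon\downarrow0,
\end{equation}
such that the following holds. For $\epsilon\in[0,\epsilon_0]$ and $R\ge R_0$, there are $\beta_c,c,C>0$ such that, at $\beta=\beta_c$,
\begin{equation}\label{e:main}
c\,\Gcal_{\eta_+}(X)\le G(X)\le C\,\Gcal_{\eta_-}(X)\qquad(X\in\Z^3).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:ng}
Let $\epsilon\in(0,\epsilon_0]$, $R\ge R_0$ and $\beta=\beta_c$. There are boxes $\Lambda_s\uparrow\Z^3$ such that the block spins $M_s=\sum_{X\in\Lambda_s}\varphi_X$ obey
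\begin{equation}
\limsup_{s\to\infty}\frac{\langle M_s^4\rangle}{\langle M_s^2\rangle^2}\le3-c\epsilon,
\end{equation}
with $c=c(\rho,K)>0$. No subsequential limit of $M_s/\langle M_s^2\rangle^{1/2}$ is Gaussian.
\end{theorem}

By \eqref{e:main}, $G$ tends to zero but is not summable. For the Ising model, this means that the system is exactly at its critical temperature \cite{ABF87,Lebo77}. The anomalous dimension is most visible after summation along a column. For small $\epsilon>0$ and $x\ne0$, \eqref{e:main} gives
\begin{equation}
c|x|^{-\eta_+}\le\sum_{t\in\Z}G(x,t)\le C|x|^{-\eta_-},
\end{equation}
whereas the sum diverges in the Gaussian model. At $\epsilon=0$ we obtain $G(x,t)\asymp(1+|x|^2+|t|)^{-1}$, the counterpart of the result $\eta=0$ of \cite{ST16}.

A two-loop calculation in \cite{PFGKS04}, for $n$ components, kinetic term $|k|^2+|\omega|$, and $2-\varepsilon$ short-range dimensions, predicts
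\begin{equation}
\eta=\frac{(n+2)(12-\pi^2)}{4(n+8)^2}\,\varepsilon^2+O(\varepsilon^3).
\end{equation}
With $n=1$ and $\varepsilon=2\epsilon$, this agrees with \eqref{e:eta}. The coefficient in \eqref{e:eta} does not depend on $\rho$, $K$ or $R$. Our upper and lower exponents agree to leading order, but we do not prove that they can be taken equal.

The proof has three main ingredients.
\begin{enumerate}
\item[(i)] We switch on the vertical couplings in order of their range, as Hutchcroft does for long-range percolation \cite{Hutc25}. This gives a flow equation of Polchinski's type \cite{Polc84}, along which every measure is a ferromagnet.
\item[(ii)] The Lee--Yang theorem bounds high Ursell functions by powers of the fourth one. Newman's inequalities \cite{Newm75} were put to a similar use for the hierarchical model in \cite{HHW01}. We prove a version with spatial decay, and it replaces the usual large-field analysis.
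\item[(iii)] The linear part of the flow is a compound Poisson process. Its smoothing properties improve the crude bounds from (ii) until the two-loop term can be read off. The flow is normalised by the true correlation length, so the value of $z$ is not needed in advance.
\end{enumerate}

\section{Reformulation of the problem}

In Section~\ref{sec:ineq} we collect the correlation inequalities that we use. In Sections~\ref{sec:flow}--\ref{sec:cov} we derive the flow equation and write it in dimensionless form.

\subsection{Correlation inequalities}\label{sec:ineq}

The \emph{Ursell function} $U_n(X_1,\dots,X_n)$ is the joint cumulant of $\varphi_{X_1},\dots,\varphi_{X_n}$. It vanishes for odd $n$. Similarly, $U_n(f_1,\dots,f_n)$ is the joint cumulant of the variables $\varphi(f_i)=\sum_Xf_i(X)\varphi_X$. The following facts hold for ferromagnetic pair interactions. The first three are finite volume statements, which pass from the Ising model to $\varphi^4$ by \cite{SG73}.
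\begin{enumerate}
\item[(I1)] For any sites, distinct or not, $(-1)^{m-1}U_{2m}$ is non-negative and is increasing in each coupling \cite{Shlo86,CJN23}.
\item[(I2)] For $f\ge0$, $\langle e^{h\varphi(f)}\rangle=e^{bh^2}\prod_k(1+h^2/\alpha_k^2)$ for all complex $h$, with $b\ge0$ and $\alpha_k>0$ \cite{Newm75}.
\item[(I3)] In a non-negative external field, the covariance of $\varphi_X$ and $\varphi_Y$ lies between $0$ and its zero-field value \cite{GHS70}.
\item[(I4)] If the vertical coupling is non-increasing in $|t|$, then the infinite volume two-point function is non-increasing in each of $|x^{(1)}|,|x^{(2)}|,|t|$ \cite{MM77,Hege77}.
\end{enumerate}

\begin{lemma}\label{lem:LY}
Let $n\ge4$ be even, let $f_1,\dots,f_n\ge0$ have finite support, and let $f=\sum_if_i$. If $|U_4(f,f,f,f)|\le M$, then
\begin{equation}
|U_n(f_1,\dots,f_n)|\le C_nM^{(n-1)/4}\min\big\{M^{1/4},\,U_2(f_1,f_2)^{1/2}\big\}.
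\end{equation}
\end{lemma}

\begin{proof}
By homogeneity we may take $M=1$. By (I2), $|U_{2m}(f,\dots,f)|=\frac{(2m)!}{m}\sum_k\alpha_k^{-2m}$ for $m\ge2$. Hence $\sum_k\alpha_k^{-4}\le1$, and so $|U_{2m}(f,\dots,f)|\le(2m)!$. Let $F(h)$ be the covariance of $\varphi(f_1)$ and $\varphi(f_2)$ in the external field $hf$, minus its value at $h=0$. Then
\[
F(h)=\sum_{m\ge2}U_{2m}(f_1,f_2,f,\dots,f)\frac{h^{2m-2}}{(2m-2)!}.
\]
By the signs in (I1), $|U_{2m}|$ is increasing in each non-negative argument. Therefore $|F(h)|\le C$ for complex $|h|\le\frac12$. For real $h$, (I3) gives $|F(h)|\le U_2(f_1,f_2)$. We apply the two-constants theorem in the upper and lower half-discs. On a small disc about $0$ the real diameter has harmonic measure at least $\frac12$, so there $|F|\le C\min\{1,U_2(f_1,f_2)^{1/2}\}$. Cauchy's estimate bounds $|U_n(f_1,f_2,f,\dots,f)|$, and this dominates $|U_n(f_1,\dots,f_n)|$.
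\end{proof}

\subsection{The flow equation}\label{sec:flow}

For $s\ge R$, let $j=j_s$ be the uniform probability distribution on $\{(0,t)\in\Z^3:|t|\le s\}$, and let
\begin{equation}
\mu_s=\beta(2+\epsilon)R^{1+\epsilon}s^{-2-\epsilon}(2\lfloor s\rfloor+1),\qquad
J_s=\int_R^s\mu_rj_r\,\frac{dr}r .
\end{equation}
Then $J_\infty=\beta J$. The \emph{model at scale $s$} has vertical coupling $J_s$. We write $G_s$ for its two-point function, so $G_s\uparrow G$. At scale $R$ the planes are independent. A dot denotes the derivative $s\partial_s$, and we often omit the label $s$.

In finite volume, $W(f)=\log\langle e^{\varphi(f)}\rangle_s$ obeys
\[
\dot W=\frac\mu2\sum_{X,Y}j(X-Y)(\partial_X\partial_YW+\partial_XW\,\partial_YW)+\text{const}.
\]
We differentiate this $n$ times at $f=0$, and obtain
\begin{equation}\label{e:Uflow}
\dot U_n=\frac\mu2\sum_{X,Y}j(X-Y)\Big(U_{n+2}(X_1,\dots,X_n,X,Y)
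+\sum_{I\subset\{1,\dots,n\}}U_{|I|+1}(X_I,X)\,U_{|I^c|+1}(X_{I^c},Y)\Big).
\end{equation}
Since $U_4\le0$, the case $n=2$ is a Riccati inequality. Comparison with the corresponding equality gives, for $s'>s$ and also in infinite volume,
\begin{equation}\label{e:res}
G_{s'}\le\sum_{k\ge0}G_s*\big((J_{s'}-J_s)*G_s\big)^{*k}.
\end{equation}
The same argument applies to an increase of $\beta$.

We call $(s,\beta)$ \emph{admissible} if $\chi_s=\sum_XG_s(X)$ is finite. By \eqref{e:res}, this is an open condition. Finitely many applications of \eqref{e:res}, starting from scale $R$, show that $G_s$ then decays exponentially. We apply Lemma~\ref{lem:LY} to point masses, with $M=3U_2(f,f)^2$. It shows that each $U_n$ decays exponentially in the diameter of its arguments, uniformly in the volume and locally uniformly in $(s,\beta)$. By dominated convergence, \eqref{e:Uflow} holds in infinite volume on the admissible set. There $U_n$ is continuous in $(s,\beta)$, in every polynomially weighted $\ell^1$ norm. We work in infinite volume from now on.

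\subsection{Change of variables}\label{sec:cov}

We define the correlation length $\xi_s$, the wave function renormalisation $Z_s$, and the correlation volume $v_s$, by
\begin{equation}
\xi_s^2=\frac1{4\chi_s}\sum_X|x|^2G_s(X),\qquad Z_s=\frac{\xi_s^2}{\chi_s},\qquad v_s=s\,\xi_s^2 .
\end{equation}
A \emph{kernel} is a translation-invariant function $F(X_1,\dots,X_n)$. Its \emph{mass} $\mass(F)$ is its sum over $X_2,\dots,X_n$. Kernels with $n=2$ are identified with functions on $\Z^3$. Let
\begin{equation}
u_n=v^{1-n/2}\chi^{-n/2}U_n,\qquad u=u_2,\qquad q=j*u .
\end{equation}
Both $u$ and $q$ are probability distributions. We indicate the scale of $u_n$, and of kernels built from it, by a superscript when needed. The scalar coordinates of the flow are
\begin{equation}
a=\mu\chi,\qquad w=2\beta(2+\epsilon)(R/s)^{1+\epsilon}\chi,\qquad\lambda=-\mass(u_4),\qquad g=\lambda/w .
\end{equation}
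Here $w$ is a continuous version of $a$, with $|a/w-1|\le1/(2s)$, and $\lambda$ is the renormalised coupling constant. Finally, let
\begin{equation}
\Ccal F=\frac v2\sum_{X,Y}j(X-Y)F(\,\cdot\,,X,Y),\qquad
\Zcal(F)=a\sum_X\Big(\frac{|x|^2}{4\xi^2}-2\Big)(\Ccal F)(X),
\end{equation}
where in the second formula $F$ has four arguments, and let
\begin{equation}
\theta=-a\,\Ccal u_4\ge0,\qquad\tau=\mass(\theta),\qquad\zeta=\Zcal(u_4).
\end{equation}

The case $n=2$ of \eqref{e:Uflow}, together with its zeroth and second moments, gives
\begin{gather}
\dot u=a(q*u-u)+\tau u-\theta,\label{e:u}\\
\frac{\dot\chi}\chi=a-\tau,\qquad\frac{\dot Z}Z=\zeta,\qquad
\frac{\dot\xi}\xi=\frac{a-\tau+\zeta}2,\qquad\frac{\dot w}w=a-1-\epsilon-\tau.\label{e:scal}
\end{gather}
For even $n\ge4$, \eqref{e:Uflow} becomes
\begin{equation}\label{e:un}
\dot u_n=\Lcal u_n+d_nu_n+a\Qcal_n+a\,\Ccal u_{n+2},\qquad
d_n=a+1-\tfrac n2+(n-1)\tau-(\tfrac n2-1)\zeta .
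\end{equation}
Here $\Lcal F=a\sum_{i=1}^n(q*_iF-F)$, where $*_i$ is convolution in the $i^{\rm th}$ argument. Also,
\[
\Qcal_n=\sum_{\{I,I^c\}}\sum_{X,Y}u_{|I|+1}(X_I,X)\,j(X-Y)\,u_{|I^c|+1}(X_{I^c},Y),
\]
with the sum over unordered partitions into two sets of size at least $3$. In particular, $\Qcal_4=0$.

Our goal is to choose $\beta$ so that $w_s$ remains close to $1$, and then to compute $\zeta_s$ for large $s$.

\section{Non-perturbative estimates}

We introduce norms in Section~\ref{sec:norms} and study the linear flow in Section~\ref{sec:lin}. In Section~\ref{sec:apriori} we bound the $u_n$ in terms of $u_4$. Unless we say otherwise, the constants $c,C$ are independent of $\epsilon,R,\beta$ and of all scales.

\subsection{Norms and hypotheses}\label{sec:norms}

Let $|X|_s=|x|/\xi_s+|t|/s$, and let $\diam_s$ denote the diameter in this norm. We use a supremum norm in the horizontal variables and an $\ell^1$ norm in the vertical ones:
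\begin{equation}
\|F\|_{s,c}=\xi_s^{2(n-1)}\sup_{x_1,\dots,x_n}\sum_{t_2,\dots,t_n}|F(X_1,\dots,X_n)|\,e^{c\diam_s(X_1,\dots,X_n)} .
\end{equation}
We write $F=O_s(m)$ if $\|F\|_{s,c}\le Cm$ for some constants $c,C>0$, and we set $N_s=\|u_4\|_{s,0}$.

In what follows $\xi_s\ge\xi_R$, and $\xi_R$ depends only on $\rho$ and $K$. Thus $\sum_xe^{-c|x|/\xi_s}\le C\xi_s^2$. Also $j\le1/s$. It follows that if $F=O_s(m)$, then $\Ccal F=O_s(m)$, and that $\mass(F)$ and $\Zcal(F)$ are $O(m)$. Similarly, a term of $\Qcal_n$ with factors $O_s(m)$ and $O_s(m')$ is $O_s(mm')$.

For a function $P$ on $\Z^3$, let
\[
|P|_{p,s}=\xi_s^{2-2/p}\Big\|\sum_t|P(\cdot,t)|\Big\|_{\ell^p(\Z^2)} .
\]
For $p=1$ this is the $\ell^1$ norm, which we write as $|P|_1$. We call $P$ a \emph{leg at scale $s$} if $|Pe^{c|\cdot|_s}|_1+|P|_{16,s}\le C$. For a leg, for $1\le n\le8$, and for $h=\frac{16-n}{30n}\ge\frac1{30}$, H\"older's inequality gives
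\begin{equation}\label{e:holder}
|Pe^{ch|\cdot|_s}|_{n,s}\le|P|_{16,s}^{1-2h}\,|Pe^{c|\cdot|_s}|_1^h\,|P|_1^h\le C|P|_1^{1/30}.
\end{equation}
A second application of H\"older's inequality shows that a \emph{star} with $n\le8$ legs obeys
\begin{equation}\label{e:star}
\St(P_1,\dots,P_n)=\sum_Y\prod_{i=1}^nP_i(X_i-Y)=O_s\big(\min_i|P_i|_1^{1/30}\big).
\end{equation}

We consider the following hypotheses, on an interval $[R,T]$ of admissible scales:
\begin{align}
&|w_s-1|\le\delta,\qquad\tau_s+|\zeta_s|\le\delta,\tag{H1}\\
&|u^s|_{16,s}\le A,\qquad N_s\le\lambda_s^{9/10},\qquad g_s\le\bar g.\tag{H2}
\end{align}
The parameters are chosen in this order: first $\delta$ small, then $A$ large, then $\bar g$ small, and finally $\epsilon_0$ and $1/R_0$ small. Under (H1), $|a-1|\le2\delta$ and $|\dot\xi/\xi-\frac12|\le2\delta$. In particular,
\begin{equation}\label{e:scale}
(T/s)^{1/3}|X|_T\le|X|_s\le(T/s)|X|_T\qquad(R\le s\le T).
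\end{equation}

At scale $R$, the Ursell functions are those of the planar model. Its $U_4(0,0,0,0)$ is non-zero, by (I1), (I2) and the fact that $\rho$ is not Gaussian. Therefore
\begin{equation}\label{e:init}
\lambda_R\asymp1/R,\qquad u_n^R=O_R(\lambda_R^{n/2-1})\quad(n=2,4,\dots,10).
\end{equation}

\subsection{The linear flow}\label{sec:lin}

In this section we assume only (H1), and constants do not depend on $A$.

\begin{lemma}\label{lem:mom}
For $s\in[R,T]$, $|u^se^{c|\cdot|_s}|_1\le C$.
\end{lemma}

\begin{proof}
Let $\Phi=\sum_Xu(X)\cosh(c_0x^{(1)}/\xi)-1$ and $\Psi=\sum_Xu(X)\cosh(c_0t/s)-1$. These are even power series in $c_0$ with non-negative coefficients, and $\Phi$ begins with $c_0^2$. For small $c_0$, both are less than $2c_0^2$ at scale $R$. Since $\theta\ge0$, \eqref{e:u} gives
\begin{align*}
\dot\Phi&\le\big(a(1+\Phi)+\tau\big)\Phi-(\dot\xi/\xi)(4\Phi-2c_0^2),\\
\dot\Psi&\le a(1+\Psi)\big((1+\Psi)\cosh c_0-1\big)+\tau\Psi-2\Psi .
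\end{align*}
The last term on each line comes from differentiating the weight. When $\Phi$ or $\Psi$ equals $2c_0^2$, the corresponding right-hand side is negative, provided $c_0$ and $\delta$ are small. Hence neither can exceed $2c_0^2$.

To justify this argument, note that the bounds pass to increasing limits of scales by Fatou's lemma. By \eqref{e:res}, an exponential moment which is finite at one scale remains finite slightly beyond it. The weights decrease strictly with $s$, so differentiation is permitted there.
\end{proof}

For $R\le s\le T$, let $P_{s,T}$ be the compound Poisson distribution with jump measure $\int_s^Ta_rq^r\frac{dr}r$. We write $P_{s,T}F$ for the convolution of a kernel $F$ with $P_{s,T}$ in every argument. If $\dot F=\Lcal F+d\,F+S$ with a scalar $d=d(s)$, then
\begin{equation}\label{e:duh}
F^T=e^{\int_R^Td(r)\frac{dr}r}P_{R,T}F^R+\int_R^Te^{\int_s^Td(r)\frac{dr}r}P_{s,T}S^s\,\frac{ds}s .
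\end{equation}
Let $e_s(x,t)=\xi_s^{-2}e^{-c(|x^{(1)}|+|x^{(2)}|)/\xi_s}1_{t=0}$, with any fixed rate $c>0$.

\begin{lemma}\label{lem:P}
Let $R\le s\le r\le T$, $Y\in\Z^3$, and $P=P_{s,T}$. Then
\begin{enumerate}
\item[(i)] $|Pe^{c|\cdot|_T}|_1\le C$;
\item[(ii)] $|P(\cdot-Y)-P|_1\le C(r/T)^c+C|Y|_r$;
\item[(iii)] $|P*e_s|_{32,T}\le C$, where $C$ depends on the rate in $e_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For small $c$, Lemma~\ref{lem:mom} and convexity give
\[
\log\sum_XP(X)e^{cx^{(1)}/\xi_T}=\int_s^Ta_r\sum_Xq^r(X)\big(\cosh(cx^{(1)}/\xi_T)-1\big)\frac{dr}r
\le C\int_s^T\frac{\xi_r}{\xi_T}\frac{dr}r\le C .
\]
The other two coordinates are treated in the same way.

(ii) By (I4), $u$ is a mixture of uniform distributions on segments $\{|x^{(1)}|\le l\}$, with $x^{(2)}$ and $t$ fixed. Under $u$, the second moment of $x^{(1)}$ is $2\xi^2$ and the fourth is at most $C\xi^4$. By the Paley--Zygmund inequality, the segments with $l\ge\xi$ have total weight at least $c$. So, except with probability $(r/T)^c$, some jump at a scale in $[r,T]$ uses a segment with $l\ge\xi_r$. We condition on the scales and segments of the jumps. On the above event, a shift by $y$ in the first coordinate changes the conditional law by at most $|y|/\xi_r$ in $\ell^1$. The second coordinate is the same. For the third, we use the uniform factor $j$ which is present in every jump.

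(iii) Let $\hat u^r(k)$, $k\in[-\pi,\pi]^2$, be the Fourier transform of $\sum_tu^r(\cdot,t)$, and define $\hat P$ in the same way. Suppose that $\xi_T|k|_\infty\ge\pi$, and let $r_k$ be the least $r\ge R$ with $\xi_r|k|_\infty\ge\pi$. For $r\ge r_k$, the mixture representation gives $\hat u^r(k)\le1-c$. By \eqref{e:u}, $r\partial_r\hat u\le a\hat u(\hat u-1)+2\delta$. Hence $\hat u^r(k)\le(r_k/r)^c+C\delta$ for $r\ge r_k$, and
\[
\hat P(k)=\exp\Big(-\int_s^Ta_r(1-\hat u^r(k))\frac{dr}r\Big)
\le C\Big(\frac{s\vee r_k}T\Big)^{1-C\delta}
\le C\Big(\frac{\xi_s\vee|k|^{-1}}{\xi_T}\Big)^{2-C\delta}.
\]
Since $|\hat e_s(k)|\le C(1+\xi_s|k|)^{-2}$, we have $|\hat P\hat e_s|\le C(1+\xi_T|k|)^{-2+C\delta}$ for all $k$. For small $\delta$, $(2-C\delta)\frac{32}{31}>2$, and the Hausdorff--Young inequality gives (iii).
\end{proof}

We take $r=\sqrt{sT}$ in (ii) and use \eqref{e:scale}. This gives $\kappa\in(0,\frac14]$, independent of small $\delta$, such that
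\begin{equation}\label{e:TV}
|P_{s,T}(\cdot-Y)-P_{s,T}|_1\le C(s/T)^{60\kappa}(1+|Y|_s).
\end{equation}
We now fix $\delta\le\kappa/100$. We also record that \eqref{e:u} implies
\begin{equation}\label{e:uP}
|u^T-P_{s,T}*u^s|_1\le2\int_s^T\tau_r\frac{dr}r,
\end{equation}
and hence, by Lemma~\ref{lem:P}(ii),
\begin{equation}\label{e:uTV}
|u^T(\cdot-Y)-u^T|_1\le C(s/T)^c+C(T/s)|Y|_T+4\int_s^T\tau_r\frac{dr}r .
\end{equation}

The next lemma says that the linear flow is bounded, and that it contracts kernels of mass zero.

\begin{lemma}\label{lem:transport}
Let $F=O_s(m)$ have $n\le8$ arguments. Then $P_{s,T}F=O_T(m)$. If also $\mass(F)=0$, then $P_{s,T}F=O_T((s/T)^{2\kappa}m)$.
\end{lemma}

\begin{proof}
For small $c'$, and for a small rate in $e_s$,
\[
\sum_{t_2,\dots,t_n}|F|\,e^{c'\diam_s}\le Cm\sum_{y\in\Z^2}\prod_{i=1}^ne_s(x_i-y,0).
\]
To see this, keep only the terms with $|y-x_1|\le\xi_s$ on the right-hand side. Suppose that $P_1,\dots,P_n$ are functions such that each $|P_i|*e_s$ is a leg at scale $T$, for every fixed rate. We insert the above bound into the convolution and use the triangle inequality for the diameter. The proof of \eqref{e:star} then gives
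\begin{equation}\label{e:conv}
P_1*_1\cdots P_n*_nF=O_T\big(m\min_i|P_i|_1^{1/30}\big).
\end{equation}
By Lemma~\ref{lem:P}(i) and (iii), this applies with $P_i=P_{s,T}$, and the first claim follows.

Now let $\mass(F)=0$. Choose a kernel $H=O_s(1)$ with $\mass(H)=1$. For $\mathbf Y=(0,Y_2,\dots,Y_n)$, let $F_{\mathbf Y}$ denote $F$ with its arguments shifted by $\mathbf Y$. Convolution is commutative, so $\sum_{\mathbf Y}H(\mathbf Y)F_{\mathbf Y}=\sum_{\mathbf Y}F(\mathbf Y)H_{\mathbf Y}$. Therefore
\begin{equation}\label{e:zero}
F=\sum_{\mathbf Y}H(\mathbf Y)(F-F_{\mathbf Y})-\sum_{\mathbf Y}F(\mathbf Y)(H-H_{\mathbf Y}).
\end{equation}
By telescoping, $P_{s,T}(F-F_{\mathbf Y})$ is a sum of $n-1$ terms of the form \eqref{e:conv}. In each, one $P_i$ equals $P_{s,T}-P_{s,T}(\cdot-Y_i)$, and the others are translates of $P_{s,T}$. The translations cost a factor $e^{c''\diam_s\mathbf Y}$, where $c''$ can be made as small as we like by lowering the rate in the final norm. By \eqref{e:TV}, each term is $O_T((s/T)^{2\kappa}me^{2c''\diam_s\mathbf Y})$. The same estimate applies to $H-H_{\mathbf Y}$, with $1$ in place of $m$. We sum over $\mathbf Y$ in \eqref{e:zero} to complete the proof.
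\end{proof}

\subsection{A priori bounds on the Ursell functions}\label{sec:apriori}

We now assume both (H1) and (H2), and we allow constants to depend on $A$. By Lemma~\ref{lem:mom}, $u^s$ is a leg. Let
\[
\Gamma_s=v\,j*u*u .
\]
The Cauchy--Schwarz inequality in $x$, the bound $j\le1/s$, and \eqref{e:holder} with $n=2$ give
\begin{equation}\label{e:Gamma}
\Gamma_s(X)\le Ce^{-c|X|_s}.
\end{equation}
Since $\dot G_s\le\mu\,j*G_s*G_s=a\Gamma_s/(sZ_s)$, it follows that
\begin{equation}\label{e:Gup}
G_{s'}(X)\le G_s(X)+C\int_s^{s'}\frac{e^{-c|X|_r}}{rZ_r}\frac{dr}r\qquad(R\le s\le s'\le T).
\end{equation}

\begin{prop}\label{prop:apriori}
For $s\in[R,T]$ and $n=4,6,8,10$, we have $u_n=O_s(N_s^{(n-1)/4})$.
\end{prop}

\begin{proof}
We use \eqref{e:Gup} between the scales $R$ and $s$, together with \eqref{e:scale}, $Z_s/Z_r\le(s/r)^\delta$, and $G_R(X)\le Ce^{-c|x|}1_{t=0}$. For every $x$ and every $L\ge1$, these give
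\begin{equation}\label{e:tail}
\xi_s^2\sum_{t:|(x,t)|_s\ge L}u(x,t)
\le C(s/R)^\delta e^{-cL(s/R)^{1/3}}+C\int_R^s(s/r)^\delta e^{-cL(s/r)^{1/3}}\frac{dr}r\le Ce^{-cL}.
\end{equation}
Partition $\Z$ into intervals of $\lceil s\rceil$ points. Given points $x_i\in\Z^2$ and intervals $I_i$ of the partition, let $f_i=\xi^2(v\chi)^{-1/2}1_{\{x_i\}\times I_i}$. By the signs in (I1),
\begin{equation}\label{e:line}
|U_n(f_1,\dots,f_n)|=\xi^{2(n-1)}\frac1s\sum_{t_1\in I_1,\dots,t_n\in I_n}|u_n(X_1,\dots,X_n)| .
\end{equation}
The case $n=4$ of \eqref{e:line} shows that Lemma~\ref{lem:LY} applies with $M=CN_s$. Let $L$ be the diameter of the union of the supports, in the norm $|\cdot|_s$. If $L\ge10$, we relabel so that $f_1,f_2$ are farthest apart. Then $U_2(f_1,f_2)\le Ce^{-cL}$, by \eqref{e:tail} and \eqref{e:line}. Since $N_s\le1$, Lemma~\ref{lem:LY} bounds \eqref{e:line} by $CN_s^{(n-1)/4}e^{-cL}$ for all $L$. It remains to sum over $I_2,\dots,I_n$.
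\end{proof}

\section{Complete renormalisation group flow}

In Section~\ref{sec:lead} we identify the leading terms of $u_4$ and $u_6$. In Section~\ref{sec:exist} we choose $\beta$ so that (H1) and (H2) hold at all scales.

\subsection{Leading behaviour of the Ursell functions}\label{sec:lead}

Let $\Tcal=\St(u,u,u,u)$, so that $\mass(\Tcal)=1$. Let $\Tcal'$ be the sum of the four stars obtained from $\Tcal$ by replacing one leg by $\theta$. For an even function $L$, consider
\begin{equation}\label{e:two}
\sum_{\{I,I^c\}}\sum_{Y,Y'}L(Y-Y')\prod_{i\in I}u(X_i-Y)\prod_{i\in I^c}u(X_i-Y'),
\end{equation}
with the sum over unordered partitions of $\{1,\dots,n\}$ into two sets of equal size. We denote \eqref{e:two} by $\Bcal[L]$ when $n=4$, and by $\Tcal_6[L]$ when $n=6$. These have three and ten terms, respectively. They are superpositions of stars with shifted arguments, so by \eqref{e:star} they are $O_s(|Le^{c|\cdot|_s}|_1)$.

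Let
\[
E=u_4+\lambda\Tcal,\qquad S=a\,\Ccal u_6-\lambda\Tcal' .
\]
Then $\mass(E)=0$. By \eqref{e:u}, $\dot\Tcal=\Lcal\Tcal+4\tau\Tcal-\Tcal'$. By \eqref{e:un}, $\dot\lambda=d_4\lambda-a\,\mass(\Ccal u_6)$. With \eqref{e:scal}, we obtain the exact equations
\begin{align}
\dot E&=\Lcal E+d_4E+S-\mass(S)\Tcal,\label{e:E}\\
\dot g/g&=\epsilon-\zeta-\mass(S)/\lambda.\label{e:g}
\end{align}
Also $\Ccal\Tcal=\frac12\Gamma(0)\,u*u$, and $\sum_X|x|^2(u*u)(X)=8\xi^2$. Therefore $\Zcal(\Tcal)=0$, and
\begin{equation}\label{e:zetaE}
\zeta=\Zcal(E).
\end{equation}
This cancellation is the reason that $\eta$ has no term of order $\epsilon$.

\begin{prop}\label{prop:lead}
Assume (H1) and (H2) on $[R,T]$, and let $\Ecal_s=\lambda_s^{1/4}+(R/s)^\kappa$. For $s\in[R,T]$, we have $|\dot\lambda|\le6\delta\lambda$, and
\begin{align}
E&=O_s(\lambda\Ecal),\label{e:Ebd}\\
u_6&=\lambda^2\Tcal_6[u]+O_s(\lambda^2\Ecal),\label{e:u6}\\
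S&=a\lambda^2\Bcal[u\Gamma]+O_s(\lambda^2\Ecal).\label{e:S}
\end{align}
\end{prop}

\begin{proof}
\emph{The four-point function.} By Proposition~\ref{prop:apriori} and (H2), $u_6=O_s(\lambda^{9/8})$ and $\theta=O_s(\lambda^{1/2})$. A function which is $O_s(m)$ is $m$ times a leg, so $S=O_s(\lambda^{9/8})$. Since $|d_4|\le5\delta$, we have $|\dot\lambda|\le6\delta\lambda$ when $\bar g$ is small. In particular, $\lambda>0$, and the ratio of its values at scales $s<s'$ is within a factor $(s'/s)^{6\delta}$ of $1$.

We apply \eqref{e:duh} to \eqref{e:E}. The initial condition and the source both have mass zero. Lemma~\ref{lem:transport} and \eqref{e:init} give $E=O_s(\lambda(R/s)^\kappa+\lambda^{9/8})$. Thus $u_4$ and $\theta$ are $O_s(\lambda)$, and $N_s\le C\lambda_s$. Proposition~\ref{prop:apriori} now improves to
\[
u_6=O_s(\lambda^{5/4}),\qquad u_{10}=O_s(\lambda^{9/4}).
\]
Repetition of the argument with this bound on $u_6$ gives \eqref{e:Ebd}, and also $\dot\lambda/\lambda=d_4+O(\lambda^{1/4})$.

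\emph{The eight-point function.} In \eqref{e:un} with $n=8$, we have $d_8\le-1$, and both $\Qcal_8$ and $\Ccal u_{10}$ are $O_s(\lambda^{9/4})$. By \eqref{e:duh}, \eqref{e:init} and Lemma~\ref{lem:transport}, $u_8=O_s(\lambda^{9/4})$.

\emph{The six-point function.} By \eqref{e:Ebd}, $\Qcal_6=\lambda^2\Tcal_6[q*u]+O_s(\lambda^2\Ecal)$. We apply \eqref{e:u} to each of the seven lines of $\Tcal_6[u]$, and obtain
\[
s\partial_s\Tcal_6[u]=\Lcal\Tcal_6[u]+a\Tcal_6[q*u]-a\Tcal_6[u]+O_s(\lambda).
\]
Hence $E_6=u_6-\lambda^2\Tcal_6[u]$ obeys
\[
\dot E_6=\Lcal E_6+d_6E_6+(d_6+a-2\dot\lambda/\lambda)\lambda^2\Tcal_6[u]+O_s(\lambda^2\Ecal).
\]
Since $d_6+a-2d_4=-\tau$, the third term on the right-hand side is also $O_s(\lambda^2\Ecal)$. Since $d_6\le-\frac12$, \eqref{e:u6} follows from \eqref{e:duh}, \eqref{e:init} and Lemma~\ref{lem:transport}.

\emph{The source.} In four of the ten terms of $\Ccal\Tcal_6[u]$, the two contracted arguments meet the same vertex. Each of these gives $\Tcal$ with one leg replaced by $\frac12\Gamma(0)\,u*u$. By \eqref{e:Ebd}, $\theta=\frac12a\lambda\Gamma(0)\,u*u+O_s(\lambda\Ecal)$. So in $S$ these four terms cancel $\lambda\Tcal'$, up to $O_s(\lambda^2\Ecal)$. The other six terms sum to $\Bcal[u\Gamma]$. This proves \eqref{e:S}.
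\end{proof}

\subsection{Existence of the critical flow}\label{sec:exist}

\begin{lemma}\label{lem:improve}
The parameters can be chosen so that the following holds. If (H1) and (H2) hold on $[R,T]$, then $\tau_T+|\zeta_T|\le\delta/4$, and the inequalities in (H2) are strict at $T$. Moreover, there is a constant $M$ such that
\begin{equation}\label{e:gup}
\dot g\le g(\epsilon-cg)\qquad(MR\le s\le T).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:lead}, each of $N,\tau,|\zeta|$ is at most $C\lambda$. This gives the claims about them when $\bar g$ is small.

Let $D_s=P_{R,s}*u^R$. Since $u^R\le Ce_R$, Lemma~\ref{lem:P}(iii) bounds $|D_T|_{32,T}$, and hence also $|D_T|_{16,T}$, by a constant $A_0$ which does not depend on $A$. We take $A=A_0+1$. By \eqref{e:u},
\[
u^T-D_T=\int_R^Te^{\int_s^T\tau_r\frac{dr}r}\,P_{s,T}*(\tau_sD_s-\theta^s)\,\frac{ds}s .
\]
We have $P_{s,T}*D_s=D_T$ and $\theta^s=O_s(\lambda_s)$. So, by Lemma~\ref{lem:P}(iii), the convolution has $|\cdot|_{32,T}$ norm at most $C\lambda_s$. The function $\tau_sD_s-\theta^s$ has mass zero, and its first absolute moment in $|\cdot|_s$ is at most $C\lambda_s$. So, by \eqref{e:TV}, the convolution has $\ell^1$ norm at most $C\lambda_s(s/T)^{60\kappa}$. By interpolation, its $|\cdot|_{16,T}$ norm is at most $C\lambda_s(s/T)^\kappa$. Therefore $|u^T|_{16,T}\le A_0+C\bar g<A$.

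By \eqref{e:g}--\eqref{e:S},
\begin{equation}\label{e:gflow}
\dot g/g=\epsilon-3a\lambda\sum_Xu(X)\Gamma(X)+O(\lambda\Ecal).
\end{equation}
The sum equals $v\,(j*u*u*u)(0)$. Convolution preserves the class of functions which are even and unimodal in each coordinate, so $j*u*u*u$ is maximal at $0$. By Lemma~\ref{lem:mom}, half of its mass lies on a set of at most $Cv$ points. The sum in \eqref{e:gflow} is therefore at least $c$. This proves \eqref{e:gup}, for $M$ large and $\bar g$ small. For $s\le MR$ we have $g_s\le C/R$. With \eqref{e:gup}, this gives $g_T\le C\max\{1/R,\epsilon\}<\bar g$.
\end{proof}

The next proof is a shooting argument of the kind used by Bleher and Sinai \cite{BS75}.

\begin{prop}\label{prop:crit}
For $\epsilon\in[0,\epsilon_0]$ and $R\ge R_0$, there is $\beta_c$ for which every scale is admissible and (H1), (H2) hold on $[R,\infty)$. For this value,
\begin{equation}\label{e:limsup}
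\limsup_{s\to\infty}\big(\lambda_s+|w_s-1|\big)\le C\epsilon .
\end{equation}
\end{prop}

\begin{proof}
Consider the interval of $\beta$ for which $|w_R-1|\le\delta$. By \eqref{e:init}, the other conditions in (H1) and (H2) hold strictly at scale $R$. Let $T(\beta)$ be the supremum of the scales up to which the model is admissible and both hypotheses hold.

Suppose that $T=T(\beta)$ is finite. The bound on $w$ and monotone convergence show that $T$ is admissible. By continuity and Lemma~\ref{lem:improve}, $|w_T-1|=\delta$. By \eqref{e:scal} and Lemma~\ref{lem:improve}, $\dot w$ has the sign of $w-1$ near $T$, so $w$ crosses this level strictly. The set of $\beta$ which exit at $1+\delta$, and the set which exit at $1-\delta$, are therefore relatively open. They are disjoint, and each contains an endpoint of the interval. By connectedness, some $\beta_c$ lies in neither.

By \eqref{e:gup}, $\limsup_s\lambda_s\le C\epsilon$. By \eqref{e:scal}, $\dot w/w=w-1+O(\epsilon+\lambda+1/s)$. If $\limsup_s|w_s-1|$ exceeded a large multiple of $\epsilon$, then $|w_s-1|$ would eventually grow until (H1) failed. This proves \eqref{e:limsup}.
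\end{proof}

\section{Analysis of the renormalisation group flow}

From now on $\beta=\beta_c$. In Sections~\ref{sec:gauss}--\ref{sec:coeff} we compute the one-loop and two-loop coefficients. In Section~\ref{sec:proofs} we prove the main results.

\subsection{The Gaussian limit}\label{sec:gauss}

We consider an arbitrary sequence of parameters $(\epsilon,R,T)$ along which
\begin{equation}\label{e:seq}
\epsilon\to0,\qquad R/T\to0,\qquad\lambda_T\to0,\qquad w_T\to1 .
\end{equation}
Let $s=\sigma T$. By \eqref{e:scal} and Proposition~\ref{prop:lead}, locally uniformly in $\sigma\in(0,1]$,
\begin{equation}\label{e:window}
a_s\to1,\qquad\Ecal_s\to0,\qquad\lambda_s/\lambda_T\to1,\qquad\chi_s/\chi_T\to\sigma,\qquad\xi_s^2/\xi_T^2\to\sigma .
\end{equation}
We rescale $\Z^3$ by $(x,t)\mapsto(x/\xi_T,t/T)$. Define $\Gs_\sigma$ on $\R^3$ by its Fourier transform,
\begin{equation}\label{e:Gs}
\hat\Gs_\sigma(k,\omega)^{-1}=|k|^2+\frac1\sigma+\int_0^\sigma\Big(1-\frac{\sin r\omega}{r\omega}\Big)\frac{dr}{r^2},
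\end{equation}
and let $\dot\Gs_\sigma=\sigma\partial_\sigma\Gs_\sigma$.

\begin{lemma}\label{lem:gauss}
Along \eqref{e:seq} and after rescaling, for each $\sigma\in(0,1]$, the probability measure $u^{\sigma T}$ converges weakly to $\sigma^{-1}\Gs_\sigma$. Also, $\Gamma_{\sigma T}$ converges locally uniformly to $\sigma\dot\Gs_\sigma$.
\end{lemma}

\begin{proof}
Fix $(k,\omega)$ and let $h(\sigma)=\hat G_{\sigma T}(k/\xi_T,\omega/T)/\chi_T$. By \eqref{e:Uflow} and \eqref{e:window},
\[
h'(\sigma)=\frac1{\sigma^2}\frac{\sin\sigma\omega}{\sigma\omega}\,h(\sigma)^2+o(1).
\]
Every subsequential limit of $h$ solves this equation without the error term. By Lemma~\ref{lem:mom} and the definition of $\xi$, it also equals $\sigma(1-\sigma|k|^2+O(\sigma^2))$ as $\sigma\downarrow0$. The only such solution is $\hat\Gs_\sigma(k,\omega)$. This proves the first claim.

It follows that $\Gamma_{\sigma T}$ converges weakly to the function with Fourier transform $\frac{\sin\sigma\omega}{\sigma\omega}\hat\Gs_\sigma^2$, which is $\sigma\dot\Gs_\sigma$. As in \eqref{e:Gamma}, for $|Y|_s\le1$,
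\[
|\Gamma_s(X-Y)-\Gamma_s(X)|\le C|u^s(\cdot-Y)-u^s|_{2,s}\le C|u^s(\cdot-Y)-u^s|_1^{1/30}.
\]
By \eqref{e:uTV}, the rescaled functions are asymptotically equicontinuous. Hence the convergence is locally uniform.
\end{proof}

By \eqref{e:Gs}, $\Gs_\sigma(x,t)=\sigma^{-1}\Gs_1(x/\sqrt\sigma,t/\sigma)$. By the lemma, $\dot\Gs_\sigma$ is continuous and non-negative. Since $\int_0^\infty(r-\sin r)r^{-3}dr=\frac\pi4$, the function $\Gs_\sigma=\int_0^\sigma\dot\Gs_r\frac{dr}r$ increases to the function $\Gs_\infty$ with Fourier transform $(|k|^2+\frac\pi4|\omega|)^{-1}$. For $m=2,3$, scaling and the substitution $\sigma=1/|t|$ give
\begin{equation}\label{e:slice}
\begin{aligned}
\int_{\R^3}|x|^{2m-4}\,\Gs_1^{m-1}\dot\Gs_1
&=2\int_0^\infty\frac{d\sigma}\sigma\int_{\R^2}|x|^{2m-4}(\Gs_\sigma^{m-1}\dot\Gs_\sigma)(x,1)\,dx\\
&=\frac2m\int_{\R^2}|x|^{2m-4}\,\Gs_\infty(x,1)^m\,dx .
\end{aligned}
\end{equation}
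We show in Appendix~\ref{app} that
\begin{equation}\label{e:ints}
\int_{\R^2}\Gs_\infty(x,1)^2dx=\frac1{2\pi^3},\qquad
\int_{\R^2}|x|^2\Gs_\infty(x,1)^3dx=\frac{12-\pi^2}{2\pi^6}.
\end{equation}

\subsection{The one-loop and two-loop coefficients}\label{sec:coeff}

We define the constants
\[
\mathsf b=\frac3{2\pi^3},\qquad\mathsf c=\frac{12-\pi^2}{24\pi^6}.
\]

\begin{prop}\label{prop:coeff}
Along \eqref{e:seq}, at scale $T$,
\begin{equation}
\dot g/g=\epsilon-(\mathsf b+o(1))g,\qquad
\zeta=(\mathsf c+o(1))\lambda^2+O\big(\lambda(R/T)^\kappa\big).
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:gauss} and \eqref{e:Gamma}, $\sum_Xu^T(X)\Gamma_T(X)\to\int\Gs_1\dot\Gs_1$. This equals $\mathsf b/3$ by \eqref{e:slice}--\eqref{e:ints}, so the first claim follows from \eqref{e:gflow}.

For the second, we insert the solution \eqref{e:duh} of \eqref{e:E} into \eqref{e:zetaE}. By Lemma~\ref{lem:transport},
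\begin{equation}\label{e:zetaint}
\zeta_T=\int_R^Te^{\int_s^Td_4\frac{dr}r}\,\Zcal_T\Big(P_{s,T}\big(S^s-\mass(S^s)\Tcal^s\big)\Big)\frac{ds}s
+O\big(\lambda_T(R/T)^\kappa\big).
\end{equation}
By \eqref{e:S}, $S^s=O_s(\lambda_s^2)$. So the same lemma bounds the integrand by $C\lambda_T^2(s/T)^\kappa$. By dominated convergence, it suffices to find the limit for fixed $\sigma=s/T$.

For fixed $\sigma$, the exponential factor tends to $1$, and the error term in \eqref{e:S} contributes $o(\lambda_T^2)$. The operator $P_{s,T}$ replaces each external leg $u^s$ of $\Bcal^s$ or $\Tcal^s$ by $P_{s,T}*u^s$. By Young's inequality this is a leg at scale $T$, with constants depending on $\sigma$. By \eqref{e:uP}, it differs from $u^T$ by $o(1)$ in $\ell^1$. By \eqref{e:star}, we may therefore replace it by $u^T$. Since $\Zcal_T(\Tcal^T)=0$, the integrand in \eqref{e:zetaint} is
\[
\lambda_T^2\Big(\Zcal_T\big(\Bcal^T[u^s\Gamma_s]\big)+o(1)\Big).
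\]
The three terms of $\Bcal[L]$ give
\[
\Ccal\Bcal[L]=\tfrac12\Gamma(0)\,\mass(L)\,u*u+u*(L\Gamma)*u .
\]
Second moments add under convolution, so
\[
\Zcal(\Bcal[L])=a\sum_X\frac{|x|^2}{4\xi^2}L(X)\Gamma(X).
\]
With $L=u^s\Gamma_s$ and $\Gamma=\Gamma_T$, this converges to $\frac14\int|x|^2\Gs_\sigma\dot\Gs_\sigma\dot\Gs_1$, by Lemma~\ref{lem:gauss} and \eqref{e:Gamma}. Finally, by \eqref{e:slice}--\eqref{e:ints},
\[
\frac14\int_0^1\frac{d\sigma}\sigma\int_{\R^3}|x|^2\,\Gs_\sigma\dot\Gs_\sigma\dot\Gs_1
=\frac18\int_{\R^3}|x|^2\,\Gs_1^2\dot\Gs_1
=\frac1{12}\cdot\frac{12-\pi^2}{2\pi^6}=\mathsf c .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:Z}
There are functions $\zeta_\pm(\epsilon)$, with $\zeta_\pm(0)=0$ and $\zeta_\pm\sim\frac{12-\pi^2}{54}\epsilon^2$, such that
\begin{equation}\label{e:Z}
cs^{\zeta_-}\le Z_s\le Cs^{\zeta_+}\qquad(s\ge R),
\end{equation}
where $c,C$ depend on $\epsilon$ and $R$. Also, $\liminf_{s\to\infty}\lambda_s\ge\epsilon/(2\mathsf b)$.
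\end{prop}

\begin{proof}
Let $\epsilon>0$. By \eqref{e:limsup}, any sequence with $\epsilon\downarrow0$ obeys \eqref{e:seq}, provided that $T$ is large enough in terms of $\epsilon$ and $R$. Since Proposition~\ref{prop:coeff} holds along every such sequence, its $o(1)$ terms are bounded, for all large $T$, by a function of $\epsilon$ alone which tends to zero. We write $o_\epsilon(1)$ for such functions.

The equation $\dot g=g(\epsilon-(\mathsf b+o_\epsilon(1))g)$ and the positivity of $g$ imply that $g_s=(1+o_\epsilon(1))\epsilon/\mathsf b$ for all large $s$. The same then holds for $\lambda_s$. The term $\lambda(R/s)^\kappa$ tends to zero, so for all large $s$,
\[
\zeta_s=(1+o_\epsilon(1))\frac{\mathsf c}{\mathsf b^2}\epsilon^2=(1+o_\epsilon(1))\frac{12-\pi^2}{54}\epsilon^2 .
\]
Integration of $\dot Z=\zeta Z$ gives \eqref{e:Z}.

If $\epsilon=0$, then \eqref{e:gup} gives $\lambda_s=O(1/\log s)$. By \eqref{e:zetaE}--\eqref{e:Ebd}, $|\zeta|\le C\lambda\Ecal$. This is integrable with respect to $ds/s$, so $Z_s\asymp1$.
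\end{proof}

\subsection{Proof of Theorems~\ref{thm:eta}--\ref{thm:ng}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:eta}]
Let $\Xi(s)=\chi_s/v_s=1/(sZ_s)$. By (H1), $|\dot\Xi/\Xi+1|\le\delta$. Let $s_X$ be the least $s\ge R$ with $|X|_s\le1$. We first show that
\begin{equation}\label{e:GXi}
G(X)\asymp\Xi(s_X),
\end{equation}
with constants depending on $\epsilon$ and $R$. The upper bound follows from \eqref{e:Gup} with $s=R$ and $s'\to\infty$. Indeed, $|X|_r\ge(s_X/r)^{1/3}$ for $R\le r<s_X$, and $G_R$ decays exponentially.

For the lower bound, we use \eqref{e:uTV} with a large fixed ratio of scales, and \eqref{e:limsup}. They show that there is $c_1>0$ such that, for small $\epsilon_0$ and all large $s$,
\[
|u^s(\cdot-Y)-u^s|_1\le\tfrac1{10}\qquad(|Y|_s\le30c_1).
\]
Each of the three slabs $\{|x^{(1)}|\le c_1\xi_s\}$, $\{|x^{(2)}|\le c_1\xi_s\}$, $\{|t|\le c_1s\}$ has ten disjoint translates by such vectors $Y$. So each has $u^s$-measure at most $\frac15$. By Lemma~\ref{lem:mom}, measure at least $\frac15$ lies on a set of at most $Cv_s$ points outside all three slabs. By (I4), $u^s(X)\ge c/v_s$ whenever $|X|_s\le c_1$. For these $X$, $G(X)\ge G_s(X)\ge c\,\Xi(s)$. We take $s$ to be a large multiple of $s_X$, and obtain \eqref{e:GXi}.

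Now define
\[
\eta_\pm=\frac{2\zeta_\pm}{1+\epsilon+\zeta_\pm},\qquad z_\pm=z(\eta_\pm)=\frac2{1+\epsilon+\zeta_\pm}.
\]
Then \eqref{e:eta} holds, $\zeta_\pm=\eta_\pm/z_\pm$, and $2-\epsilon z_\pm=z_\pm+\eta_\pm$. By (H1), $\chi_s\asymp s^{1+\epsilon}$. Hence $\Xi(s)\asymp s^\epsilon\xi_s^{-2}$, and \eqref{e:Z} gives $cs^{1/z_-}\le\xi_s\le Cs^{1/z_+}$.

By \eqref{e:scale}, $s_{(x,t)}\asymp\max\{s_{(x,0)},s_{(0,t)}\}$. So it suffices to prove \eqref{e:main} when $x=0$ and when $t=0$. We have $s_{(0,t)}\asymp1+|t|$, and \eqref{e:Z} gives
\[
c(1+|t|)^{-1-\eta_+/z_+}\le\Xi(s_{(0,t)})\le C(1+|t|)^{-1-\eta_-/z_-}.
\]
At $s=s_{(x,0)}$ we have $\xi_s\asymp1+|x|$, and hence $c(1+|x|)^{z_+}\le s\le C(1+|x|)^{z_-}$. Therefore
\[
c(1+|x|)^{\epsilon z_+-2}\le\Xi(s_{(x,0)})\le C(1+|x|)^{\epsilon z_--2}.
\]
With \eqref{e:GXi}, these are the required bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ng}]
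We have $u_4\le0$, $u_4=O_s(\lambda)$ and $\mass(u_4)=-\lambda$. So there is a constant $L$ such that half of the mass of $u_4$ comes from configurations with $\diam_s\le L$. Let $\Lambda_s=\{(x,t):|x|_\infty\le2L\xi_s,\ |t|\le2Ls\}$.

By (I1), the fourth Ursell function of the critical model is at least as large in absolute value as that of the model at scale $s$. Hence
\[
3\langle M_s^2\rangle^2-\langle M_s^4\rangle\ge c\,\lambda_sv_s^2\chi_s^2 .
\]
By \eqref{e:Gup}, $G\le G_s+C\chi_s/v_s$, and so $\langle M_s^2\rangle\le Cv_s\chi_s$. The first claim now follows from the lower bound on $\lambda_s$ in Proposition~\ref{prop:Z}. By (I2), $\langle e^{hM_s}\rangle\le e^{h^2\langle M_s^2\rangle/2}$ for real $h$. Thus moments converge along any weakly convergent subsequence of the normalised block spins, and the limit is not Gaussian.
\end{proof}

\appendix
\section{Proof of (\ref{e:ints})}\label{app}

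For $y>0$, let
\[
f(y)=\int_0^\infty\frac{e^{-yr}}{1+r^2}\,dr,\qquad h=-f' .
\]
Then $f(0)=\frac\pi2$ and $h'=f-1/y$. We write $\hat\Gs_\infty=\int_0^\infty e^{-r|k|^2-\pi r|\omega|/4}dr$ and invert the Gaussian and Cauchy factors. This gives
\begin{equation}\label{e:Gf}
\Gs_\infty(x,1)=\int_0^\infty\frac{e^{-|x|^2/4r}}{4\pi r}\,\frac{r/4}{1+(\pi r/4)^2}\,dr
=\frac1{4\pi^2}f\Big(\frac{\pi|x|^2}{16}\Big).
\end{equation}
By rotation of the contour, the function $H=h+if$ has the representations
\[
H(y)=\int_0^\infty\frac{e^{-r}}{r-iy}\,dr=\int_0^\infty\frac{e^{iyr}}{1+r}\,dr .
\]
All integrals below are over $(0,\infty)$. The second representation and Plancherel's theorem give $\int(f^2+h^2)=\pi$. By the first, $H$ is analytic in the first quadrant and real on the imaginary axis. It is $O(1/|y|)$ at infinity and has a logarithmic singularity at $0$. Another rotation shows that $\int H^2$ and $\int H^3$ are purely imaginary. Therefore
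\[
\int f^2=\int h^2=\frac\pi2,\qquad\int h^3=3\int f^2h=f(0)^3=\frac{\pi^3}8 .
\]
Next, $(f^2h+\frac23h^3)'=f^3-(f^2+2h^2)/y$. We multiply by $y$ and integrate by parts, to obtain
\[
\int yf^3=\int(f^2+2h^2)-\int\big(f^2h+\tfrac23h^3\big)=\frac{3\pi}2-\frac{\pi^3}8=\frac{\pi(12-\pi^2)}8 .
\]
With $y=\pi|x|^2/16$, the area element is $dx=16\,dy$. By \eqref{e:Gf}, the two integrals in \eqref{e:ints} equal $\pi^{-4}\int f^2$ and $4\pi^{-7}\int yf^3$. These have the stated values.

\end{document}
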